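\documentclass{amsart}
\usepackage{amssymb, enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cay}{Cay}

\title[$K$-theory of group algebras acting on $L^p$-spaces]
{Dependence on $p$ in the $K$-theory of group algebras acting on $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $K$-theory of the algebra $F^p_\lambda(G)$ of $p$-pseudofunctions of a discrete group, together with its pairing with the canonical trace. We construct a finitely generated group $G$ such that, for every $p\neq 2$, the reduced $C^*$-algebra of $G$ contains projections whose traces are not attained on $K_0(F^p_\lambda(G))$. The range of the trace on $K_0(F^p_\lambda(G))$ takes infinitely many values as $p$ varies in $(1,2)$.

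As an application, the canonical map from the symmetrized $p$-pseudofunctions on $G$ to $C^*_\lambda(G)$ induces an isomorphism in $K$-theory only when $p=2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every discrete group $G$ gives rise to a scale of Banach algebras
\[
F^p_\lambda(G)=\overline{\lambda_p(\C[G])}\subseteq\B(\ell^p(G)),\qquad p\in[1,\infty),
\]
where $\lambda_p$ is the left regular representation. These are Herz's algebras of $p$-pseudofunctions \cite{Her}. They include $\ell^1(G)$ for $p=1$, and $C^*_\lambda(G)$ for $p=2$.

A basic problem is to decide which features of these algebras depend on $p$. Gardella and Thiel \cite{GT} showed that the isometric isomorphism class of $F^p_\lambda(\Z)$ determines $p$ up to conjugation, by reducing the question to a norm computation for the group $\Z_2$. By contrast, $K$-theory has been found to ignore the exponent:
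\begin{enumerate}
\item[(a)] The $K$-groups of the $L^p$-analogs of the Cuntz algebras do not depend on $p$ (Phillips \cite{Phi}).
\item[(b)] The groups $K_*(F^p_\lambda(G))$ do not depend on $p$ for a large class of groups with a Banach version of the rapid decay property (Liao and Yu \cite{LY}).
\item[(c)] The same holds, for $p\in(1,\infty)$, for \'etale groupoids of polynomial growth (Austad, Ortega and Palmstr{\o}m \cite{AOP}).
\end{enumerate}
Whether this is a general phenomenon is one of the main questions on $L^p$-operator algebras; see \cite{LY} for groups, and \cite{FA} for a recent discussion concerning Roe algebras.

To compare different exponents one uses, as in \cite{LY}, the completion $F^{p,*}_\lambda(G)$ of $\C[G]$ in the norm $\max\{\|\lambda_p(f)\|,\|\lambda_{p'}(f)\|\}$, where $p'$ is conjugate to $p$. By interpolation, the identity of $\C[G]$ extends to contractive homomorphisms
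\begin{equation}\label{eq:compare}
F^p_\lambda(G)\longleftarrow F^{p,*}_\lambda(G)\longrightarrow C^*_\lambda(G).
\end{equation}
The natural form of the question is whether these maps always induce isomorphisms in $K$-theory. All three algebras carry the trace $\tau(f)=f(1)$, and both maps preserve it. A positive answer would therefore imply that the countable group
\[
R_p(G)=\tau_*\big(K_0(F^p_\lambda(G))\big)\subseteq\C
\]
is independent of $p$.

We show that the answer is negative for every $p\neq2$, with a single example. There is a finitely generated group $G$ with the following properties (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}):
\begin{enumerate}
\item There is a free abelian group $\Lambda\subseteq R_2(G)$ of infinite rank such that $\Lambda\cap R_p(G)$ has finite rank for every $p\neq 2$.
\item This rank tends to infinity as $p\to2$. Thus infinitely many different groups occur among the $R_p(G)$, for $p\in(1,2)$.
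\item For $p\neq2$, no homomorphism $K_0(C^*_\lambda(G))\to K_0(F^p_\lambda(G))$ preserves the trace, and the cokernel of $K_0(F^{p,*}_\lambda(G))\to K_0(C^*_\lambda(G))$ has infinite rank.
\end{enumerate}
We do not compute these $K$-groups, and we do not decide whether they are isomorphic as bare abelian groups.

In Section~2 we construct a compact family of groups $G_\sigma$, and projections in $C^*_\lambda(G_\sigma)$ whose traces depend on $\sigma$. Several of the ideas there are borrowed. Groups containing expanders are due to Gromov \cite{Gro}, and we use the version of Osajda \cite{Osa}. Spectral projections of expanders were used by Higson, Lafforgue and Skandalis \cite{HLS} to disprove the Baum--Connes conjecture with coefficients. Austin \cite{Aus} used uncountable families of quotients of a lamplighter group to obtain kernels of irrational von Neumann dimension.

Some of our projections have irrational trace. By a theorem of L\"uck \cite{Luc}, the Baum--Connes assembly map for $G$ is therefore not surjective. We have an unverified recollection that a projection of irrational trace in a reduced group $C^*$-algebra was announced in a 2026 preprint of OpenAI. Section~2 may overlap with that work, and we claim no priority for this consequence.

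The dependence on $p$ is established in Section~3. It comes from the group $\Z_2\times\Z_2$: for $p\neq2$, a unital functional of norm one on $F^p_\lambda(\Z_2\times\Z_2)$ can take a negative value on an idempotent. We use this to show that certain signed averages of the traces of the groups $G_\sigma$ are contractive, although their coefficients have exponentially large absolute sum. A Baire category argument then shows that, for generic $\sigma$, idempotents over $F^p_\lambda(G_\sigma)$ can reproduce only finitely many of the traces found in Section~2.

\medskip
All groups are discrete, and $\F_2$ is the field with two elements. For a matrix $f\in M_m(\C[G])$, we write $\|f\|_p$ for its operator norm on $\ell^p(\{1,\dots,m\}\times G)$, and $|f|_1$ for the sum of the absolute values of all its coefficients. Thus $\|f\|_p\le|f|_1$. A function $\psi\colon G\to\C$ is extended linearly to $\C[G]$, and then to matrices by summing over the diagonal. A path in a graph is \emph{reduced} if it does not backtrack, and a \emph{cycle} is a simple closed path.

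\section{A family of groups and their projections}

In this section we define the groups $G_\sigma$ and produce projections in their reduced $C^*$-algebras; see Theorem~\ref{thm:projections}. We start from a labelled sequence of expanders.

\begin{thm}[\cite{LPS}, \cite{Osa}]\label{thm:graphs}
There exist finite connected $14$-regular graphs $X_n$, for $n\in\N$, a finite set $S$ with a fixed-point free involution $s\mapsto s^{-1}$, and a labelling of the oriented edges of all the $X_n$ by $S$, in which opposite edges have inverse labels, such that:
\begin{enumerate}
\item the girths $g_n$ satisfy $g_n\geq100$, $g_n\to\infty$, and $\log|X_n|=O(g_n)$;
\item apart from the simple eigenvalue $14$, the adjacency eigenvalues of $X_n$ have absolute value at most $2\sqrt{13}$;
\item the edges leaving any vertex have distinct labels;
\item a reduced path in $X_n$ of length at least $g_n/100$ is the only path in $\bigsqcup_m X_m$ with its label.
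\end{enumerate}
\end{thm}

The graphs are a subsequence of the non-bipartite Ramanujan graphs $X^{13,q}$ of \cite{LPS}. Their diameters are $O(g_n)$, so Theorem~1 of \cite{Osa} provides the labelling. Counting reduced paths from a vertex gives
\begin{equation}\label{eq:size}
|X_n|\geq 13^{g_n/2-1}.
\end{equation}
By a \emph{full tree} in $X_n$ we mean a subgraph isomorphic to the complete rooted binary tree of depth $\lfloor g_n/4\rfloor$. Each $X_n$ contains one.

Fix a finite vector space $V$ over $\F_2$, a subset $V_{\mathrm{act}}\subseteq V\setminus\{0\}$ with $|V_{\mathrm{act}}|\le|V|/28$, and a bijection $v\mapsto S(v)$ from $V_{\mathrm{act}}$ onto the set of $14$-element subsets of $S$. The elements of $V_{\mathrm{act}}$ are called \emph{active}. Define $w_n\in V^{X_n}$ by letting $w_n(x)$ be the active element for which $S(w_n(x))$ is the set of labels of the edges leaving $x$. Put
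\[
Y=\F_2^2\qquad\text{and}\qquad A=V\oplus Y.
\]
The components of an $A$-valued function $c$ are denoted by $c_V$ and $c_Y$. The dual space of $A^{X_n}$ is $(A^*)^{X_n}$.

\begin{lma}\label{lma:codes}
For all large $n$, there is a subspace $C_n\subseteq A^{X_n}$ such that:
\begin{enumerate}
\item $\dim C_n\le 2^{g_n/5}$;
\item no nonzero element of $C_n^\perp$ is supported in a ball of radius $3g_n/100$;
\item if $c\in C_n$ and $\varepsilon\in\F_2$, and if $c_V+\varepsilon w_n$ is active at all vertices of some full tree, then $c=0$ and $\varepsilon=1$.
\end{enumerate}
\end{lma}
\begin{proof}
Write $g=g_n$ and $D=\lfloor2^{g/5}\rfloor$. Let $C_n$ be the range of a uniformly random linear map $L\colon\F_2^D\to A^{X_n}$. Then (1) holds.

A ball of radius $3g/100$ has at most $16^{3g/100}=2^{3g/25}$ vertices, and a given nonzero functional annihilates $C_n$ with probability $2^{-D}$. Thus (2) fails with probability at most
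\[
|X_n|\,|A|^{2^{3g/25}}\,2^{-D}.
\]

A full tree has $t\geq2^{g/4}-1$ vertices, and there are at most $|X_n|14^t$ full trees. For $z\neq0$, the function $(Lz)_V+\varepsilon w_n$ is uniformly distributed in $V^{X_n}$, so it is active on a given full tree with probability at most $28^{-t}$. Since $0$ is not active, (3) fails with probability at most
\[
2^{D+1}|X_n|\,2^{-t}.
\]
Both bounds tend to zero, because $\frac3{25}<\frac15<\frac14$ and $\log|X_n|=O(g)$.
\end{proof}

We discard finitely many of the graphs and fix such a subspace $C_n$ for every remaining $n$. Let $\Gamma$ be the group generated by $S$ whose relators are the labels of the closed paths in these graphs. Its Cayley graph $\Cay(\Gamma)$ has an edge labelled $s$ from $x$ to $xs$. The only fact that we need about $\Gamma$ is Greendlinger's lemma for graphical small cancellation.

\begin{thm}\label{thm:Greendlinger}
Every nonempty reduced word that represents the identity of $\Gamma$ has a subword which labels a subpath $\beta$ of a cycle $c$ in some $X_n$, with $|\beta|>\frac{97}{100}|c|$.
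\end{thm}

This is standard. By Lemma~2.13 in \cite{Gru}, the word bounds a van Kampen diagram whose faces are labelled by cycles of the graphs and whose interior arcs are pieces. By part~(4) of Theorem~\ref{thm:graphs}, such a diagram satisfies the condition $C'(1/100)$, and the classical argument for Theorem~V.4.4 in \cite{LS} applies to it. See also \cite{Oll}.

Every label-preserving map $X_n\to\Cay(\Gamma)$ is injective. Otherwise the label of a nontrivial geodesic in $X_n$ would represent the identity. By Theorem~\ref{thm:Greendlinger} and part~(4) of Theorem~\ref{thm:graphs}, this geodesic would contain more than half of a cycle, which is impossible.

We call such a map a \emph{block} of \emph{level} $n$, and we use it to identify $X_n$ with a subgraph $B$ of $\Cay(\Gamma)$. We write $g_B=g_n$, and $d_B$ for the path metric of $B$. The group $\Gamma$ permutes the blocks of level $n$ by left translation, and each vertex lies in exactly $|X_n|$ of them. Part~(4) of Theorem~\ref{thm:graphs} shows that a reduced path $\beta$ contained in two distinct blocks $B$ and $B'$ satisfies
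\begin{equation}\label{eq:piece}
|\beta|<\tfrac1{100}\min\{g_B,g_{B'}\}.
\end{equation}
Theorem~\ref{thm:Greendlinger} says that every nonempty reduced closed path in $\Cay(\Gamma)$ has a subpath running along more than $\frac{97}{100}$ of a cycle in some block. We draw two consequences.

\begin{lma}\label{lma:chain}
Let $m\geq1$, and let $B_0,\dots,B_m$ be blocks with $B_{i-1}\neq B_i$ for $1\le i\le m$. Let $x_0,\dots,x_{m+1}$ be vertices with $x_i,x_{i+1}\in B_i$ for $0\le i\le m$. If
\[
d_{B_i}(x_i,x_{i+1})>3g_{B_i}/100\qquad\text{for }1\le i\le m,
\]
then $x_0\neq x_{m+1}$.
\end{lma}
\begin{proof}
Join $x_i$ to $x_{i+1}$ by a geodesic of $B_i$, and cancel the backtracking at each junction. By \eqref{eq:piece}, what remains is a reduced path $\beta_0\beta_1\cdots\beta_m$, where $\beta_i$ is a geodesic of $B_i$, and $|\beta_i|>g_{B_i}/100$ for $i\geq1$. The segment $\beta_0$ may be empty.

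Suppose that this path is closed. Then it has a subpath $\beta$ running along a cycle $c$ of a block $B$, with $|\beta|>\frac{97}{100}|c|$. If $\beta$ contains all of $\beta_i$ for some $i\geq1$, then $B_i=B$ by \eqref{eq:piece}. Since consecutive blocks are distinct, $\beta$ overlaps at most three segments. At most one of these has $B_i=B$, and at most two have $B_i\neq B$.

An overlap of the first kind is a geodesic of $B$ lying on $c$, so its length is at most $|c|/2$. An overlap of the second kind has length less than $|c|/100$. Hence $|\beta|\le\frac{52}{100}|c|$, a contradiction.
\end{proof}

\begin{lma}\label{lma:trap}
Let $F$ be a nonempty finite subgraph of $\Cay(\Gamma)$ in which every vertex has degree at least $3$. Then $F$ contains a full tree of some block.
\end{lma}
\begin{proof}
Suppose not. Say that a finite reduced path is \emph{held} by a block $B$ if it ends with at least $g_B/100$ consecutive edges of $B$. By \eqref{eq:piece}, a path is held by at most one block.

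A reduced path in $F$ that is held by $B$ has a reduced continuation in $F$, of length at most $g_B/4$, whose last edge is its only edge outside $B$. Otherwise all reduced continuations in $F$ of length at most $\lfloor g_B/4\rfloor$ would lie in $B$. There are at least two choices at each step, and $B$ has girth $g_B$, so these continuations would contain a full tree. We call a continuation of this kind an \emph{exit} from $B$.

Build an infinite reduced path in $F$ as follows. If the path built so far is held by a block, append an exit from that block. Otherwise append any edge of $F$ that does not backtrack.

We claim that the resulting path never has $g_B/2$ consecutive edges in a block $B$. Consider the moment at which a maximal run of edges in $B$ reaches length $\lceil g_B/100\rceil$. The path is then held by $B$, and it was not held by $B$ one step earlier. In the middle of an exit, the path is held by the same block as one step earlier. So we are not in the middle of an exit, and an exit from $B$ begins at this moment. The run therefore has length less than $\lceil g_B/100\rceil+g_B/4<g_B/2$, which proves the claim.

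By Theorem~\ref{thm:Greendlinger}, the path never visits a vertex twice. This contradicts the finiteness of $F$.
\end{proof}

Consider the finitely generated lamplighter group
\[
W=N\rtimes\Gamma,\qquad N=\bigoplus_{\Gamma}A^*,
\]
where $\Gamma$ acts by left translation. For a block $B$ of level $n$, the subgroup $N_B\subseteq N$ of elements supported in $B$ is identified with $(A^*)^{X_n}$. Let $M_B\subseteq N_B$ be the copy of $C_n^\perp$. These subgroups are independent in the following strong sense.

\begin{prop}\label{prop:independent}
Let $\mathcal F$ be a nonempty finite set of blocks, and let $r_B\in M_B\setminus\{0\}$ for $B\in\mathcal F$. Then $r=\sum_{B\in\mathcal F}r_B$ is nonzero, and it is not supported in any block outside $\mathcal F$.
\end{prop}
\begin{proof}
Call $x_1,B_1,x_2,\dots,B_m,x_{m+1}$, with $m\geq1$, a \emph{chain} if the $B_i$ belong to $\mathcal F$, consecutive blocks are distinct, and $x_i,x_{i+1}$ are points of $\supp r_{B_i}$ with $d_{B_i}(x_i,x_{i+1})>3g_{B_i}/100$. By part~(2) of Lemma~\ref{lma:codes}, for every $x\in\supp r_B$ there is $x'\in\supp r_B$ with $d_B(x,x')>3g_B/100$. In particular, chains exist.

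The vertices of a chain are distinct by Lemma~\ref{lma:chain}, so there is a longest chain. Its endpoint $x_{m+1}$ lies in $\supp r_B$ only for $B=B_m$, since otherwise the chain could be extended. Hence $r(x_{m+1})\neq0$, and likewise $r(x_1)\neq0$. If a block $B_0\notin\mathcal F$ contained both endpoints, we would contradict Lemma~\ref{lma:chain} by taking $x_0=x_{m+1}$.
\end{proof}

\begin{df}\label{df:groups}
A \emph{pattern} on $X_n$ is a function $\kappa\colon X_n\to Y\cup\{*\}$. A \emph{completion} of $\kappa$ is an element $y\in Y^{X_n}$ that agrees with $\kappa$ wherever $\kappa(x)\neq*$. Put
\[
C_n(\kappa)=C_n+\operatorname{span}\{(w_n,y)\colon y\text{ is a completion of }\kappa\}\subseteq A^{X_n}.
\]
Let $\sigma=(\sigma_n)_{n\in\N}$ be a sequence of patterns, one on each $X_n$. For a block $B$ of level $n$, let $H_{\sigma,B}\subseteq M_B$ be the copy of $C_n(\sigma_n)^\perp$. Then $H_\sigma=\sum_BH_{\sigma,B}$ is a normal subgroup of $W$, and we set
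\[
G_\sigma=W/H_\sigma.
\]
We write $\tau_\sigma$ for the indicator function of $H_\sigma$, which is the canonical trace of $G_\sigma$ pulled back to $W$. For $f\in M_m(\C[W])$, we write $\|f\|_{p,\sigma}$ for the norm of its image in $M_m(F^p_\lambda(G_\sigma))$.
\end{df}

By Proposition~\ref{prop:independent}, the sum $\sum_BM_B$ is direct, and
\begin{equation}\label{eq:local}
H_\sigma\cap N_B=H_{\sigma,B}
\end{equation}
for every block $B$. An element of $\bigoplus_BM_B$ has only finitely many nonzero components. It follows that, for each $g\in W$, the number $\tau_\sigma(g)$ depends on only finitely many coordinates of $\sigma$.

We now single out the patterns that produce spectral gaps. For $j\in\N$, put
\[
I_j=\Big[\big(1+\tfrac1{j+1}\big)2^{-j},\ 2^{1-j}\Big].
\]
These intervals are disjoint, but the gap between $I_{j+1}$ and $I_j$ becomes small relative to their lengths as $j\to\infty$.

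\begin{df}\label{df:types}
A pattern on $X_n$ has \emph{type} $j$ if, for each of its completions $y$, the proportion of vertices $x$ with $y(x)=0$ belongs to $I_j$. Let $\Sigma_n$ be the finite set of patterns on $X_n$ that have a type. It contains the zero pattern. Let $\Sigma=\prod_n\Sigma_n$, with the product topology. For $\sigma\in\Sigma$, set
\[
\mu_n=\frac1{2|C_n|}\qquad\text{and}\qquad
t_j(\sigma)=\sum_{n\colon\sigma_n\text{ has type }j}\mu_n.
\]
\end{df}

\begin{thm}\label{thm:projections}
We have $\sum_n\mu_n\le1$. For every $\sigma\in\Sigma$ and every $j\in\N$, there is a projection in $C^*_\lambda(G_\sigma)$ with trace $t_j(\sigma)$.
\end{thm}
\begin{proof}
The Pontryagin dual of $N/H_\sigma$ is the compact group
\[
\Omega=\{\omega\in A^\Gamma\colon\omega|_B\in C_n(\sigma_n)\text{ for all $n$ and all blocks $B$ of level }n\},
\]
so $C^*_\lambda(G_\sigma)=C(\Omega)\rtimes_r\Gamma$. For $\omega\in\Omega$, let $\Pi_\omega$ be the representation on $\ell^2(\Gamma)$ in which $\sum_\gamma a_\gamma u_\gamma$ has matrix entry $a_\gamma(x^{-1}\omega)$ at $(x,x\gamma)$. The direct sum of these representations is faithful, and
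\[
\tau(a)=\int_\Omega\langle\Pi_\omega(a)\delta_1,\delta_1\rangle\,d\omega,
\]
where $d\omega$ is normalized Haar measure.

Given $\omega\in\Omega$, call a block $B$ of level $n$ \emph{marked} if $\omega_V|_B=w_n$. The completions of $\sigma_n$ form an affine subspace. Fixing one completion $y_0$, we can thus write each element of $C_n(\sigma_n)$ as
\[
c+\varepsilon(w_n,y_0)+(0,y'),
\]
with $c\in C_n$, with $\varepsilon\in\F_2$, and with $y'$ supported on $\sigma_n^{-1}(*)$. We record two facts.
\begin{enumerate}[label=(\roman*)]
\item If $\omega_V$ is active on a full tree of $B$, then $B$ is marked and $\omega_Y|_B$ is a completion of $\sigma_n$.
\item The set of $\omega$ for which $B$ is marked has measure $\mu_n$.
\end{enumerate}
The first follows from part~(3) of Lemma~\ref{lma:codes}. The same statement shows that $w_n$ has exactly one preimage under the linear map $(c,\varepsilon)\mapsto c_V+\varepsilon w_n$, so this map is injective. By \eqref{eq:local}, restriction to $B$ maps $\Omega$ onto $C_n(\sigma_n)$. Hence $\omega_V|_B$ is uniformly distributed on a group of order $2|C_n|$ containing $w_n$, which gives (ii).

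Call the edge from $x$ to $xs$ \emph{open} if $\omega_V(x)$ and $\omega_V(xs)$ are active, $s\in S(\omega_V(x))$, and $s^{-1}\in S(\omega_V(xs))$. The open edges form a graph $O_\omega$ on $\Gamma$ with degrees at most $14$. Every marked block is a connected component of $O_\omega$, and distinct marked blocks are disjoint.

Let $O'_\omega$ be the union of the other components. We claim that its adjacency operator has norm at most $2\sqrt{28}$. By Lemma~\ref{lma:trap} and (i), every nonempty finite subgraph of $O'_\omega$ has a vertex of degree at most $2$. Removing such vertices one at a time, we can orient any finite subgraph so that all out-degrees are at most $2$. Its adjacency matrix is then $D+D^*$, where $D$ has row sums at most $2$ and column sums at most $14$. Schur's test gives $\|D\|\le\sqrt{28}$, and the claim follows.

Let $a=\sum_{s\in S}a_su_s$, where $a_s\in C(\Omega)$ indicates that the edge from $1$ to $s$ is open. Then $\Pi_\omega(a)$ is the adjacency operator of $O_\omega$. By the claim and part~(2) of Theorem~\ref{thm:graphs}, the self-adjoint element $a$ has spectrum in $[-11,11]\cup\{14\}$. Its spectral projection $e$ at $14$ therefore belongs to $C^*_\lambda(G_\sigma)$, and
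\[
\Pi_\omega(e)=\sum_{B\text{ marked}}P_B,
\]
where $P_B$ is the orthogonal projection onto the span of the indicator function of $B$.

Let $b\in C(\Omega)$ indicate that $\omega_Y(1)=0$. Then
\[
\Pi_\omega(ebe)=\sum_{B\text{ marked}}\frac{|\{x\in B\colon\omega_Y(x)=0\}|}{|B|}\,P_B.
\]
By (i), the coefficient of a marked block of level $n$ lies in $I_j$, where $j$ is the type of $\sigma_n$. So the spectrum of $ebe$ is contained in the compact set $\{0\}\cup\bigcup_jI_j$, in which each $I_j$ is open and closed. Let $e_j\in C^*_\lambda(G_\sigma)$ be the spectral projection of $ebe$ for $I_j$. Then $\Pi_\omega(e_j)$ is the sum of the $P_B$ over the marked blocks whose pattern has type $j$.

The vertex $1$ lies in $|X_n|$ blocks of level $n$. Each is marked with probability $\mu_n$, and each satisfies $\langle P_B\delta_1,\delta_1\rangle=1/|X_n|$. We conclude that $\tau(e_j)=t_j(\sigma)$, and in the same way that $\sum_n\mu_n=\tau(e)\le1$.
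\end{proof}

In particular, each function $t_j$ is continuous on $\Sigma$.

\section{An application: Does \texorpdfstring{$K_0(F^p_\lambda(G))$}{K0(Fp(G))} depend on \texorpdfstring{$p$}{p}?}

Here we prove that, for generic $\sigma$ and every $p\neq2$, the number $t_j(\sigma)$ lies outside $R_p(G_\sigma)$ once $j$ is large. Changing $\sigma_n$ from type $j$ to type $j+1$ changes $t_j(\sigma)$ by $\mu_n$. We will see that an idempotent over $F^p_\lambda$ cannot follow this change, because signed measures bridge the gap between $I_j$ and $I_{j+1}$.

We first describe the functionals to be used.

\begin{df}
Let $p\in[1,\infty)$. A function $\psi$ on a group $M$ is a \emph{$p$-coefficient} if $\psi(r)=\langle\rho(r)\xi,\zeta\rangle$ for some isometric representation $\rho$ of $M$ on a finite-dimensional $\ell^p$-space and some vectors with $\|\xi\|_p\le1$ and $\|\zeta\|_{p'}\le1$.
\end{df}

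Characters are $p$-coefficients. The class of $p$-coefficients is closed under composition with group homomorphisms, under products (use tensor products), and under convex combinations (use direct sums). The next lemma is an elementary instance of the functoriality studied in \cite{GT}.

\begin{lma}\label{lma:transfer}
Let $M$ be a locally finite subgroup of a group $G$, and let $\psi$ be a $p$-coefficient of $M$, extended by zero to $G$. Then $|\psi(f)|\le\|f\|_p$ for all $f\in\C[G]$.
\end{lma}
\begin{proof}
Let $M_0$ be the finite group generated by $M\cap\supp f$, and let $f_0=f|_{M_0}$. Convolution by $f_0$ on $\ell^p(M_0)$ is a compression of $\lambda_p(f)$, so its norm is at most $\|f\|_p$. The isometry
\[
\xi\mapsto|M_0|^{-1/p}\big(\rho(r^{-1})\xi\big)_{r\in M_0}
\]
intertwines $\rho|_{M_0}$ with an $\ell^p$-direct sum of copies of the regular representation of $M_0$. Hence $|\psi(f)|\le\|\rho(f_0)\|\le\|f\|_p$.
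\end{proof}

The following computation is the only place where $p\neq2$ is used.

\begin{eg}\label{eg:Klein}
For $s\in\R$, let $\theta_s$ be the signed measure on $Y$ with mass $s$ at $0$ and mass $(1-s)/3$ at each of the other three points. Its Fourier transform
\[
\widehat\theta_s(\ell)=\sum_{y\in Y}\theta_s(y)(-1)^{\ell(y)},\qquad\ell\in Y^*\cong\Z_2\times\Z_2,
\]
equals $1$ at $\ell=0$, and $(4s-1)/3$ elsewhere.

Let $p_0\in[1,2)$. We claim that there is $\eta=\eta(p_0)\in(0,1]$ such that $\widehat\theta_{-\eta}$ is a $p$-coefficient of $Y^*$ for all $p\in[1,p_0]$. Choose $t>3$ with $t^{p_0-1}<3$, and consider the functions
\[
\xi=(t,-1,-1,-1)\qquad\text{and}\qquad\zeta=(t^{p-1},-1,-1,-1)
\]
on $Y^*$, where the first coordinate corresponds to $0$. Then $\langle\xi,\zeta\rangle=t^p+3=\|\xi\|_p\|\zeta\|_{p'}$, and $\langle\lambda_p(\ell)\xi,\zeta\rangle=2-t-t^{p-1}$ for $\ell\neq0$. After normalizing, we obtain the $p$-coefficient $\widehat\theta_{s(p)}$, where
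\[
s(p)=\frac{(t-3)(t^{p-1}-3)}{4(t^p+3)}<0.
\]
Choose $\eta\in(0,1]$ with $s(p)\le-\eta$ for all $p\in[1,p_0]$. Then $\widehat\theta_{-\eta}$ is a convex combination of $\widehat\theta_{s(p)}$ and the trivial character $\widehat\theta_1$, and the claim follows.
\end{eg}

Fix $p_0$ and $\eta$ as in the example. For a pattern $\kappa$ on $X_n$, let $\Theta_\kappa$ be the product signed measure on $Y^{X_n}$ whose factor at $x$ is $\theta_{-\eta}$ if $\kappa(x)=*$, and the point mass at $\kappa(x)$ otherwise. It is supported on the completions of $\kappa$ and has total mass $1$. Its total variation is $(1+2\eta)^{|\kappa^{-1}(*)|}$, so the next estimate is far stronger than what the triangle inequality gives.

\begin{prop}\label{prop:signed}
Fix a sequence of patterns $\sigma$ and a level $n$. For any pattern $\kappa$ on $X_n$, let $\sigma[\kappa]$ be the sequence obtained by replacing $\sigma_n$ with $\kappa$, and set
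\[
\psi_\kappa=\sum_{y\in Y^{X_n}}\Theta_\kappa(y)\,\tau_{\sigma[y]}.
\]
Then $|\psi_\kappa(f)|\le\|f\|_{p,\sigma[\kappa]}$ for all $f\in\C[W]$ and all $p\in[1,p_0]$.
\end{prop}
\begin{proof}
Let $H$ be the direct sum of the groups $M_B$, for $B$ of level $n$, and the groups $H_{\sigma,B}$, for $B$ of any other level. It contains $H_{\sigma[\kappa]}$ and all the $H_{\sigma[y]}$, so $\psi_\kappa$ vanishes outside $H$.

For $r\in H$ and a block $B$ of level $n$, we regard the component $r_B$ as an element of $C_n^\perp$. Then $r\in H_{\sigma[y]}$ if and only if $r_B(w_n,y)=0$ for all such $B$. For a set $E$ of blocks of level $n$, define a homomorphism
\[
h_E\colon H\to C_n^\perp,\qquad h_E(r)=\sum_{B\in E}r_B.
\]
Choose $E$ at random, including each block independently with probability $1/2$. Then
\[
\tau_{\sigma[y]}(r)=\E\,(-1)^{h_E(r)(w_n,y)}\qquad\text{for }r\in H.
\]
Let $y_0$ be the completion of $\kappa$ by zeros. Summing against $\Theta_\kappa$, we get $\psi_\kappa=\E\,\psi^E$ on $H$, where
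\[
\psi^E(r)=(-1)^{h_E(r)(w_n,y_0)}\prod_{x\colon\kappa(x)=*}\widehat\theta_{-\eta}\big(h_E(r)(x)|_Y\big).
\]

If $r\in H_{\sigma[\kappa]}$, then $h_E(r)$ annihilates $(w_n,y)$ for every completion $y$ of $\kappa$. Hence $h_E(r)(w_n,y_0)=0$, and $h_E(r)(x)|_Y=0$ whenever $\kappa(x)=*$. So each factor of $\psi^E$ is a $p$-coefficient composed with a homomorphism defined on $H/H_{\sigma[\kappa]}$. Thus $\psi^E$ is a $p$-coefficient of this locally finite subgroup of $G_{\sigma[\kappa]}$. Now apply Lemma~\ref{lma:transfer} and average over $E$.
\end{proof}

We describe $K_0$-classes by finitely supported data, using the usual Newton iteration. For a square matrix $f$ over a group algebra, define
\[
f_0=f\qquad\text{and}\qquad f_{k+1}=3f_k^2-2f_k^3.
\]
An induction shows that
\begin{equation}\label{eq:growth}
3\max\{1,|f_k|_1\}\le\big(3\max\{1,|f|_1\}\big)^{3^k}.
\end{equation}

\begin{lma}\label{lma:Newton}
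Let $G$ be a group and let $p\in[1,\infty)$.
\begin{enumerate}
\item If $f\in M_m(\C[G])$ and $\|f^2-f\|_p\le1/8$, then $(f_k)_k$ converges to an idempotent $f_\infty\in M_m(F^p_\lambda(G))$, and $\|f_k-f_\infty\|_p\le|1-2f|_1\,2^{-2^k}$.
\item The group $R_p(G)$ consists of the numbers $\lim_k\tau(f_k)-l$, where $l\in\Z$ and $f$ is a square matrix over $\Q(i)[G]$ with $\|f^2-f\|_p<1/8$.
\item Each element of $R_2(G)$ belongs to $R_q(G)$ for all $q$ sufficiently close to $2$.
\end{enumerate}
\end{lma}
\begin{proof}
(1). With $\Delta_k=f_k^2-f_k$, we have
\begin{gather*}
f_{k+1}-f_k=(1-2f_k)\Delta_k,\qquad\Delta_{k+1}=\Delta_k^2(4\Delta_k-3),\\
1-2f_{k+1}=(1-2f_k)(1-2\Delta_k).
\end{gather*}
Inductively, $\|\Delta_{k+1}\|_p\le4\|\Delta_k\|_p^2\le\frac12\|\Delta_k\|_p$. It follows that $4\|\Delta_k\|_p\le2^{-2^k}$ and $\|1-2f_k\|_p\le2\|1-2f\|_p$. So the sequence converges to an idempotent, and
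\[
\|f_k-f_\infty\|_p\le4\|1-2f\|_p\|\Delta_k\|_p.
\]

(2). Every $K_0$-class has the form $[e]-l[1]$, with $e$ an idempotent matrix. If $f$ is close enough to $e$, then the last estimate, with $k=0$, shows that $f_\infty$ is close to $e$. The two idempotents are then similar and have the same trace. The converse inclusion follows from (1).

(3). If $\|f^2-f\|_2<1/8$, then $\|f^2-f\|_q<1/8$ for $q$ near $2$, by the Riesz--Thorin theorem. Now use (2).
\end{proof}

Part (3) is a simple case of the continuity in $p$ proved in \cite{LY}. We come to the main step.

\begin{prop}\label{prop:nowheredense}
Let $p_0\in[1,2)$, let $\eta=\eta(p_0)$, and let $j\geq4/\eta$ be an integer. Let $a_0,\dots,a_j\in\Z$ with $a_j\neq0$, and put
\[
T(\sigma)=a_0+a_1t_1(\sigma)+\dots+a_jt_j(\sigma).
\]
Given $f\in M_m(\C[W])$, let $Z$ be the set of all $\sigma\in\Sigma$ such that
\begin{enumerate}
\item $\|f^2-f\|_{p,\sigma}\le1/8$ for some $p\in[1,p_0]$, and
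\item $\lim_k\tau_\sigma(f_k)=T(\sigma)$.
\end{enumerate}
Then $Z$ is closed and nowhere dense in $\Sigma$.
\end{prop}
\begin{proof}
For $\xi\in\C[W]^m$, the $\ell^p$-norm of its image in $\C[G_\sigma]^m$ is continuous in $(p,\sigma)$, because each $\tau_\sigma(g)$ is locally constant in $\sigma$. Testing the inequality in (1) on such vectors, we see that it defines a closed subset of the compact space $[1,p_0]\times\Sigma$. Thus (1) defines a closed subset of $\Sigma$. On this set the continuous functions $\sigma\mapsto\tau_\sigma(f_k)$ converge uniformly, by Lemma~\ref{lma:Newton}. Since $T$ is continuous, $Z$ is closed.

Suppose that $Z$ has an interior point $\sigma$. For every large $n$, we then have $\sigma[\kappa]\in Z$ for all $\kappa\in\Sigma_n$. Fix such an $n$, and use the notation of Proposition~\ref{prop:signed}. Below, $C$ and $c$ denote positive constants that are independent of $n$, $k$ and $\kappa$.

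Let $T_0$ be the value of $T(\sigma)$ with the contribution of level $n$ removed. Then $|T_0|\le\sum_i|a_i|$, and
\[
T(\sigma[\kappa])=
\begin{cases}
T_0+a_j\mu_n&\text{if $\kappa$ has type }j,\\
T_0&\text{if $\kappa$ has type }j+1.
\end{cases}
\]

Let $\kappa$ have type $j$. Each completion $y$ of $\kappa$ is itself a pattern of type $j$, so $\tau_{\sigma[y]}(f_k)\to T_0+a_j\mu_n$ as $k\to\infty$. Since $\Theta_\kappa$ has total mass $1$, the sequence $\psi_\kappa(f_k)$ has the same limit. Moreover, $\sigma[\kappa]$ satisfies (1), so Proposition~\ref{prop:signed} and Lemma~\ref{lma:Newton} control the rate of convergence:
\begin{equation}\label{eq:typej}
|\psi_\kappa(f_k)-T_0-a_j\mu_n|\le C\,2^{-2^k}\qquad\text{if $\kappa$ has type }j.
\end{equation}
Lemma~\ref{lma:Newton} also gives
\begin{equation}\label{eq:typej1}
|\tau_{\sigma[y]}(f_k)-T_0|\le C\,2^{-2^k}\qquad\text{if $y\in Y^{X_n}$ has type }j+1.
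\end{equation}
For arbitrary $\kappa$ and $y$, with or without a type, Proposition~\ref{prop:signed} and \eqref{eq:growth} give
\begin{equation}\label{eq:crude}
|\psi_\kappa(f_k)|\le C^{3^k}\qquad\text{and}\qquad|\tau_{\sigma[y]}(f_k)|\le C^{3^k}.
\end{equation}

Now let $\boldsymbol\kappa$ be a random pattern on $X_n$ with independent entries. Each entry is $*$ with probability $2^{-j-1}$, is $0$ with probability $2^{-j}(1+\eta/4)$, and is otherwise uniform on $Y\setminus\{0\}$. The expected value of each factor of $\Theta_{\boldsymbol\kappa}$ is $\theta_s$, where
\[
s=2^{-j}(1+\eta/4)-2^{-j-1}\eta=2^{-j}(1-\eta/4).
\]
Since $s\in(0,1)$, this is a probability measure. Let $\mathbf y\in Y^{X_n}$ have independent entries with law $\theta_s$. By independence, $\E\,\Theta_{\boldsymbol\kappa}$ is the law of $\mathbf y$. Therefore
\begin{equation}\label{eq:match}
\E\,\psi_{\boldsymbol\kappa}(f_k)=\E\,\tau_{\sigma[\mathbf y]}(f_k)\qquad\text{for all }k.
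\end{equation}

Since $\frac1{j+1}<\frac\eta4\le\frac14$, both $2^{-j}(1+\eta/4)$ and $2^{-j}(3/2+\eta/4)$ lie in the interior of $I_j$, while $s$ lies in the interior of $I_{j+1}$. The first two numbers are the expected proportions of entries of $\boldsymbol\kappa$ lying in $\{0\}$ and in $\{0,*\}$. By Hoeffding's inequality, $\boldsymbol\kappa$ has type $j$ with probability at least $1-2e^{-c|X_n|}$. Likewise, $\mathbf y$ has type $j+1$ with probability at least $1-2e^{-c|X_n|}$.

Combining \eqref{eq:typej}--\eqref{eq:match}, and enlarging $C$, we obtain
\[
\mu_n\le|a_j|\mu_n\le2C\,2^{-2^k}+C^{3^k}e^{-c|X_n|}\qquad\text{for all }k.
\]
Take $k=g_n$. By \eqref{eq:size}, and since $\sqrt{13}>3$, the right-hand side is $O(2^{-2^{g_n}})$ as $n\to\infty$. On the other hand, $\mu_n\geq2^{-1-2^{g_n/5}}$ by part~(1) of Lemma~\ref{lma:codes}. For large $n$ this is a contradiction.
\end{proof}

We can now prove the main result.

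\begin{thm}\label{thm:main}
There exist a finitely generated group $G$ and a free abelian subgroup $\Lambda\subseteq\R$ of infinite rank such that:
\begin{enumerate}
\item $\Lambda$ is generated by traces of projections in $C^*_\lambda(G)$, so $\Lambda\subseteq R_2(G)$;
\item $\Lambda\cap R_p(G)$ has finite rank for every $p\in[1,\infty)\setminus\{2\}$;
\item the rank of $\Lambda\cap R_p(G)$ tends to infinity as $p\to2$.
\end{enumerate}
One can take $G=G_\sigma$ for any $\sigma$ in a dense $G_\delta$ subset of $\Sigma$.
\end{thm}
\begin{proof}
Consider the sets $Z$ of Proposition~\ref{prop:nowheredense} for which $p_0$ is rational and $f$ has coefficients in $\Q(i)$. There are countably many of them. By Baire's theorem, the complement of their union is a dense $G_\delta$ subset of $\Sigma$. Choose $\sigma$ in it, and write $G=G_\sigma$ and $t_j=t_j(\sigma)$. As a quotient of $W$, the group $G$ is finitely generated.

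Every matrix over $\Q(i)[G]$ lifts to a matrix over $\Q(i)[W]$. By part~(2) of Lemma~\ref{lma:Newton} and the choice of $\sigma$, we therefore have
\begin{equation}\label{eq:avoid}
a_1t_1+\dots+a_jt_j\notin R_p(G)
\end{equation}
whenever $p_0\in[1,2)$ is rational, $p\in[1,p_0]$, $j\geq4/\eta(p_0)$, and the $a_i$ are integers with $a_j\neq0$.

Let $\Lambda$ be generated by the numbers $t_j$ with $j\geq4/\eta(1)$. Since $0\in R_1(G)$, these numbers are linearly independent over $\Z$ by \eqref{eq:avoid}. Part~(1) follows from Theorem~\ref{thm:projections}.

Let $p<2$, and choose a rational $p_0\in[p,2)$. By \eqref{eq:avoid}, the group $\Lambda\cap R_p(G)$ is contained in the group generated by the finitely many $t_j$ with $j<4/\eta(p_0)$. This proves (2) for $p<2$. For $p>2$, the map $g\mapsto g^{-1}$ extends by duality to an isometric, trace-preserving anti-isomorphism $F^p_\lambda(G)\to F^{p'}_\lambda(G)$. Hence $R_p(G)=R_{p'}(G)$, and (2) holds in this case too.

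Finally, by part~(3) of Lemma~\ref{lma:Newton}, any finitely many of the $t_j$ belong to $R_p(G)$ for all $p$ close enough to $2$. This proves (3).
\end{proof}

\begin{cor}\label{cor:main}
Let $G$ be as in Theorem~\ref{thm:main}, and let $p\in[1,\infty)\setminus\{2\}$.
\begin{enumerate}
\item For all $q$ sufficiently close to $2$, including $q=2$, there is no trace-preserving homomorphism $K_0(F^q_\lambda(G))\to K_0(F^p_\lambda(G))$.
\item The cokernel of the map $K_0(F^{p,*}_\lambda(G))\to K_0(C^*_\lambda(G))$ has infinite rank.
\end{enumerate}
\end{cor}
\begin{proof}
(1). For such $q$, the rank of $\Lambda\cap R_q(G)$ exceeds that of $\Lambda\cap R_p(G)$, so $R_q(G)\not\subseteq R_p(G)$.

(2). Both maps in \eqref{eq:compare} preserve the trace, so every class in the image has its trace in $R_p(G)$. The cokernel thus maps onto $R_2(G)/(R_2(G)\cap R_p(G))$. This group contains $\Lambda/(\Lambda\cap R_p(G))$, which has infinite rank.
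\end{proof}

Infinitely many projections are needed in Theorem~\ref{thm:main}. By part~(3) of Lemma~\ref{lma:Newton}, no single trace value can separate the exponent $2$ from all the others.

The method has limits. Our group has torsion, and the category argument does not provide a finite presentation. We do not know whether there is a torsion-free or a finitely presented example. We also do not know whether some group satisfies $R_p(G)=R_q(G)$ only when $p$ and $q$ are equal or conjugate, which would be the exact $K$-theoretic counterpart of the theorem of Gardella and Thiel for $\Z$.

\end{document}
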